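\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introsig}{Theorem~\ref{thm:signature}}
\newtheorem*{introker}{Theorem~\ref{thm:kernel}}
\newtheorem*{introlens}{Theorem~\ref{thm:lens}}
\newtheorem*{introgen}{Theorem~\ref{thm:generators}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\RP{\mathbb{RP}}
\def\cP{\mathcal{P}}
\def\cD{\mathcal{D}}
\def\sign{\operatorname{sign}}
\def\rank{\operatorname{rank}}
\def\Coker{\operatorname{Coker}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title[Topological rational homology cobordism]
{Signatures and topological rational homology cobordism of 3-manifolds}
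\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rational homology cobordism, Casson-Gordon invariants, Linking forms, Whitney towers}

\begin{abstract}
We show that Casson-Gordon signatures of prime power order obstruct a 3-manifold from bounding a topological rational homology ball, with no further hypothesis on the ball. As an application, we disprove the conjecture that the linking form classifies rational homology 3-spheres up to topological rational homology cobordism: the kernel of the linking form homomorphism contains $\Z^\infty\oplus(\Z/2)^\infty$. We also show, in both the topological and smooth categories, that the rational homology cobordism group has infinite rank modulo all plumbed manifolds and all surgeries on links with a bounded number of components. The method obstructs Whitney tower cobordisms in cases where amenable signatures over Strebel's class give no information.
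\end{abstract}

\maketitle

\section{Introduction}

Signature defects are the principal tool for showing that two 3-manifolds are not topologically homology cobordant. Their use rests on two facts about a hypothetical cobordism $W$: a chosen coefficient system extends over $W$, and the twisted homology of $W$ is small. Building on \cite{COT03,CO12}, Cha obtained the required control for amenable groups in Strebel's class $D(R)$, even when $W$ is only a Whitney tower cobordism \cite[Theorem~3.2]{Cha14}. That argument passes from acyclicity over $R=\Z/p$ or $\Q$ to twisted coefficients. It says nothing about \emph{rational} homology cobordisms between rational homology spheres. For these only $R=\Q$ is available, and a finitely generated group with finite abelianization has no nontrivial homomorphism to a group in $D(\Q)$ \cite{Str74,HS83}.

This missing case is our subject. Let $\Theta$ be the group of rational homology 3-spheres, under connected sum, modulo those which bound topological rational homology 4-balls. The linking form gives a surjection
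\[
\Theta\longrightarrow W(\Q/\Z)
\]
onto the Witt group of linking forms, which has exponent four. Every integral homology sphere bounds a contractible topological 4-manifold \cite{Fre82}, and it has been conjectured that, in the same spirit, this surjection is an isomorphism; see Kim and Livingston \cite{KL14}. We show that it is far from injective.

\subsubsection*{Signature theorem}

For a character $\chi\colon H_1(M)\to S^1$ of finite order, let $\rho(M,\chi)$ be the Casson-Gordon signature and let $b(M,\chi)$ be the first twisted Betti number. The following is the case of rational homology balls of our main result.

\begin{introsig}
Suppose $M$ bounds a topological rational homology 4-ball $W$, and $p$ is a prime. Let $P$ be the group of characters of $M$ of $p$-power order which extend over $W$. Then every $\chi\in P$ satisfies
\[
|\rho(M,\chi)|\le b(M,\chi)+1,
\]
and $P$ is generated by characters satisfying $|\rho(M,\chi)|+b(M,\chi)\le 1$.
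\end{introsig}

The group $P$ is a metabolizer of the linking form, so this is an effective obstruction. For instance, $L(9,1)$ has metabolic linking form and bounds no topological rational homology ball.

The twisted homology of $W$ for a given extension of $\chi$ cannot be bounded in terms of~$M$, since $H_1(W)$ may need arbitrarily many generators. The new idea is to change the extension. We prove that among the finitely many extensions of $\chi$ there is always one for which the relative first homology vanishes (Theorem~\ref{thm:extension}). The proof uses the determinant identity behind the principal ideal theorem of class field theory.

\subsubsection*{The linking form and lens spaces}

The last assertion of Theorem~\ref{thm:signature} has a strong consequence for connected sums: the metabolizer is generated by characters supported on at most two summands. This leads to the following results.

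\begin{introker}
The kernel of $\Theta\to W(\Q/\Z)$ contains $\Z^\infty\oplus(\Z/2)^\infty$.
\end{introker}

\begin{introlens}
A connected sum of lens spaces of prime orders bounds a topological rational homology ball if and only if its summands can be grouped into pairs $\{L,-L\}$.
\end{introlens}

In particular $\#^4L(3,1)$ does not bound. In the smooth category, sums of lens spaces that bound were classified by Lisca using Donaldson's theorem \cite{Lis07}. Theorem~\ref{thm:lens} says that for prime orders the topological answer is the same.

\subsubsection*{Generators of the cobordism group}

By a \emph{plumbed manifold} we mean the boundary of a plumbing of disk bundles over 2-spheres along a tree. Lens spaces are plumbed. So are the Seifert manifolds over $S^2$, and the links of normal surface singularities which are rational homology spheres; see \cite{Neu81}.

\begin{introgen}
For $r\ge1$, let $\cP_r\subset\Theta$ be the subgroup generated by the plumbed rational homology spheres together with all rational homology spheres $N$ such that $\dim H_1(N;\Z/5)<r$. There are infinitely many 3-manifolds with first homology $(\Z/5)^r$ which are linearly independent in $\Theta/\cP_r$. The same holds for smooth rational homology cobordism.
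\end{introgen}

Thus neither the topological nor the smooth group is generated by plumbed manifolds and surgeries on knots, or on links with any bounded number of components. To our knowledge this is new in the smooth category as well. Related smooth results are that the quotient by lens spaces has infinite rank \cite{ACP20}, and that Seifert manifolds do not generate the integral homology cobordism group \cite{HHSZ}.

\subsubsection*{Whitney tower cobordism}

Our proofs apply to a weaker notion than a rational homology ball, modeled on the solvable cobordisms of \cite{Cha14}. In Section~\ref{sec:whitney} we use this to obstruct Whitney tower cobordisms of height two between manifolds with cyclic first homology, where the amenable signature theorem sees only abelian invariants.

We do not treat characters whose order is not a prime power, so the weaker conjecture of \cite{KL14}, that $\Theta$ splits along primes, is not settled here. Nor do we answer the question on non-solvable amenable groups raised in \cite[Section~3.3]{Cha14}.

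All manifolds are compact, connected and oriented, and 4-manifolds are topological. Homology has integer coefficients unless others are shown.

\section{Extending characters}\label{sec:extension}

A \emph{$p$-character} of a space $X$ is a homomorphism $\psi\colon H_1(X)\to S^1$ whose order is a power of the prime~$p$. We write $H_*(X;\psi)$ for homology with coefficients in $\C$ twisted by~$\psi$.

\begin{theorem}\label{thm:extension}
Suppose $(X,Y)$ is a pair of connected finite CW complexes with $H_1(X,Y)$ finite, and $\psi_0$ is a $p$-character of~$X$. Then there is a $p$-character $\psi$ of $X$ which agrees with $\psi_0$ on $Y$ and satisfies $H_1(X,Y;\psi)=0$.
\end{theorem}

\begin{proof}
Up to homotopy, $X$ is obtained from $Y$ by attaching loops $x_1,\dots,x_d$ at the base point and then cells of dimension at least two. We may assume $d\ge1$. The attaching maps of the relative 2-cells are words in $\pi_1(Y)*\langle x_1,\dots,x_d\rangle$, and $A=H_1(X,Y)$ is the quotient of $\Z^d$ by the lattice spanned by their exponent vectors. Since $A$ is finite, there are products $r_1,\dots,r_d$ of these words and their inverses whose exponent vectors are a basis of the lattice.

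Let $J=(\partial r_i/\partial x_j)$ be the $d\times d$ matrix of Fox derivatives, with entries in $\Z[\pi_1(X)]$. Its augmentation has determinant $\pm|A|$. Its rows are boundaries in the relative chain complex of the universal cover, and that complex is zero in degree zero and free of rank $d$ in degree one. Therefore
\begin{equation}\label{eq:det}
\det\psi(J)\ne0 \quad\Longrightarrow\quad H_1(X,Y;\psi)=0.
\end{equation}

Let $B$ be the maximal $p$-group quotient of $A$, and let $\alpha\colon\pi_1(X)\to B$ be the natural map. It is trivial on $\pi_1(Y)$ and on each $r_i$, so Fox's fundamental formula gives
\[
\sum_j\alpha(\partial r_i/\partial x_j)\,(\alpha(x_j)-1)=0 \quad\text{in }\Z[B].
\]
Multiplying by the adjugate matrix, we see that $D=\det\alpha(J)$ satisfies $D(\alpha(x_j)-1)=0$ for all~$j$. The $\alpha(x_j)$ generate $B$, so $D=c\sum_{g\in B}g$ for an integer~$c$. Augmenting gives $c\,|B|=\pm|A|$. Hence $c$ is prime to $p$, and $D$ is nonzero in $(\Z/p)[B]$.

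Choose a root of unity $\zeta\ne1$ of $p$-power order such that the values of $\psi_0$ are powers of~$\zeta$. Define a ring homomorphism
\[
\Phi\colon \Z[\pi_1(X)]\longrightarrow \Z[\zeta][B],\qquad \Phi(g)=\psi_0(g)\,\alpha(g).
\]
We have $\Z[\zeta]/(1-\zeta)=\Z/p$, and $\Phi$ reduces to $\alpha$ modulo $1-\zeta$. So $\det\Phi(J)$ reduces to $D$ and is a nonzero element of $\C[B]$. Some character $\beta$ of $B$ does not vanish on it. Put $\psi=\psi_0\cdot(\beta\circ\alpha)$. This is a $p$-character which agrees with $\psi_0$ on $Y$, and $\det\psi(J)=\beta(\det\Phi(J))\ne0$. Now apply~\eqref{eq:det}.
\end{proof}

The evaluation of $D$ is classical. It is the key step in Witt's proof of Furtw\"angler's principal ideal theorem; see \cite[Chapter~XIII]{AT}. A special case of Theorem~\ref{thm:extension} is the following fact, essentially due to Casson and Gordon \cite{CG86}.

\begin{corollary}\label{cor:cyclic}
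If $X$ is a connected finite complex and $H_1(X)$ is finite with cyclic $p$-primary part, then $H_1(X;\psi)=0$ for every $p$-character~$\psi$.
\end{corollary}

\begin{proof}
We may assume that $\psi$ is nontrivial and that $X$ contains a circle $Y$ generating the $p$-primary part. A $p$-character is determined by its restriction to $Y$, so $H_1(X,Y;\psi)=0$ by Theorem~\ref{thm:extension}. Also $H_1(Y;\psi)=0$.
\end{proof}

\begin{remark}
The prime power hypothesis is needed. If $X$ is the trefoil exterior and $Y$ is a meridian, then a character of order six is determined by its restriction to $Y$, and it has $H_1(X,Y;\psi)\ne0$.
\end{remark}

Compact topological manifolds have the homotopy type of finite complexes, so these results apply to them.

\section{Signature theorem for rational homology balls}\label{sec:signature}

For a closed 3-manifold $M$ and a character $\chi$ of finite order, put $b(M,\chi)=\dim H_1(M;\chi)$. The invariant $\rho(M,\chi)$ of \cite{CG78,APS75} is additive under connected sum and changes sign with the orientation. If $M=\partial W$ and $\chi$ extends to a character $\psi$ of $W$ of finite order, then
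\begin{equation}\label{eq:rho}
\rho(M,\chi)=\sign_\psi W-\sign W,
\end{equation}
where $\sign_\psi W$ is the signature of the intersection form on $H_2(W;\psi)$. This holds for topological $W$, since the signature defect of a closed topological 4-manifold vanishes.

For a rational homology sphere $M$, let $X_p(M)$ be its group of $p$-characters, written additively. The linking form identifies $X_p(M)$ with the $p$-primary part of $H_1(M)$. So $X_p(M)$ carries a nonsingular linking form, and $\perp$ refers to this form.

The next definition is a rational analogue of a 1-solvable cobordism \cite[Definition~2.8]{Cha14}.

\begin{definition}
A \emph{rational 1-solution} for a rational homology sphere $M$ is a 4-manifold $W$ with $\partial W=M$, $b_1(W)=0$ and $b_2(W)=2m$, for which there are classes $\ell_1,\dots,\ell_m$, $d_1,\dots,d_m$ in $H_2(W;\Z[H_1(W)])$ whose equivariant intersections are
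\[
\lambda(\ell_i,\ell_j)=0,\qquad \lambda(\ell_i,d_j)=\delta_{ij}.
\]
A $p$-character of $M$ is \emph{null over $W$} if it extends to a $p$-character $\psi$ of $W$ for which the intersection form on $H_2(W;\psi)$ has rank~$2m$.
\end{definition}

A rational homology ball is the case $m=0$, which is all that is needed outside Section~\ref{sec:whitney}. For every character $\psi$ of $W$, the $\ell_i$ and $d_j$ span a nonsingular subspace of $H_2(W;\psi)$ of dimension $2m$ and signature zero. In particular $\sign W=0$, and a character which is null over $W$ has $\rho=0$.

\begin{theorem}[Signature Theorem]\label{thm:signature}
Suppose $W$ is a rational 1-solution for $M$. Let $P\subset X_p(M)$ be the subgroup of characters which extend over~$W$. Then $P=P^\perp$, and the following hold.
\begin{enumerate}
\item Every $\chi\in P$ satisfies $|\rho(M,\chi)|\le b(M,\chi)+1$.
\item Suppose $Y\subset M$ is a connected subcomplex, $\chi\in P$ is nontrivial on $Y$, and $H_1(Y;\chi)=0$. Then there is $\chi'\in P$ which agrees with $\chi$ on $Y$ and satisfies
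\[
|\rho(M,\chi')|+b(M,\chi')\le1.
\]
Moreover $\chi'$ can be chosen so that it is null over $W$ if $b(M,\chi')=1$.
\item $P$ is generated by characters satisfying $|\rho(M,\chi)|+b(M,\chi)\le1$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Signature Theorem~\ref{thm:signature}}

We first record a standard duality argument; compare \cite[Section~4]{COT03} and \cite[Section~4.5]{Cha14}. The letter $T$ denotes the torsion submodule.

\begin{lemma}\label{lem:metabolizer}
Let $W$ be a rational 1-solution for $M$, with $b_2(W)=2m$. Let $\psi$ be a character of $W$ whose intersection form has rank $2m$. Suppose either that $\psi$ is trivial and $R=\Z$, or that $\psi$ has values in a cyclotomic ring $\Z[\zeta]$ and $R$ is the localization of $\Z[\zeta]$ at a nonzero prime ideal invariant under complex conjugation. Then, with coefficients twisted by $\psi$, the kernel $Z$ of
\[
i_*\colon TH_1(M;R)\longrightarrow TH_1(W;R)
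\]
is its own annihilator under the linking form. In particular $TH_1(M;R)$ has even length.
\end{lemma}

\begin{proof}
Let $x\in Z$, and write $x=\partial y$ with $y\in H_2(W,M;R)$. The intersection matrix of the $\ell_i$ and $d_j$ is invertible over~$R$. After subtracting a combination of these classes from $y$, which does not change $\partial y$, we may assume that $y$ pairs trivially with all of them.

Over the quotient field $K$ of $R$ we have $\partial y=0$, so $y$ lies in the image of $H_2(W;K)$. This image has dimension $2m$, so it is spanned by the $\ell_i$ and $d_j$. Hence $y=0$ over $K$. We conclude that $Z=\partial\bigl(TH_2(W,M;R)\bigr)$.

Since $R$ is a principal ideal domain, Poincar\'e duality identifies $TH_2(W,M;R)$ with the conjugate $K/R$-dual of $TH_1(W;R)$, and identifies $\partial$ with the adjoint of $i_*$. The image of the adjoint is the annihilator of the kernel of~$i_*$. Thus $Z=Z^\perp$.
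\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signature}]
A $p$-character of $M$ extends to a $p$-character of $W$ exactly when it vanishes on the kernel of $H_1(M)\to H_1(W)$. So $P=P^\perp$ by Lemma~\ref{lem:metabolizer} with $R=\Z$.

Suppose $\psi$ is a $p$-character of $W$ such that $\chi=\psi|_M$ is nontrivial and
\begin{equation}\label{eq:good}
H_1(W,M;\psi)=0.
\end{equation}
Write $h_i=\dim H_i(W;\psi)$ and $b=b(M,\chi)$. We have $h_0=h_4=0$, and $h_3=0$ by \eqref{eq:good} and duality. The Euler characteristic of $W$ is $1+2m$, so $h_2=1+2m+h_1$. In the exact sequence
\[
H_2(W;\psi)\longrightarrow H_2(W,M;\psi)\longrightarrow H_1(M;\psi)\longrightarrow H_1(W;\psi)\longrightarrow0
\]
the second term has dimension $h_2$. So the first map, and with it the intersection form, has rank
\begin{equation}\label{eq:rank}
h_2-(b-h_1)=2m+(1+2h_1-b).
\end{equation}
Splitting off the subspace spanned by the $\ell_i$ and $d_j$ and using \eqref{eq:rho}, we obtain
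\begin{equation}\label{eq:bound}
|\rho(M,\chi)|\le 1+2h_1-b,\qquad h_1\le b.
\end{equation}

(1) We may assume that $\chi$ is nontrivial. Theorem~\ref{thm:extension} for the pair $(W,M)$ gives an extension of $\chi$ satisfying \eqref{eq:good}. Now use \eqref{eq:bound}.

(2) The group $H_1(W,Y)$ is finite. Theorem~\ref{thm:extension} for the pair $(W,Y)$ gives a $p$-character $\psi$ of $W$ which agrees with $\chi$ on $Y$ and has $H_1(W,Y;\psi)=0$. Since $H_1(Y;\psi)=0$, we get $h_1=0$. The character $\chi'=\psi|_M$ is nontrivial, so $H_0(M;\psi)=0$ and \eqref{eq:good} holds. The inequality follows from \eqref{eq:bound}. If $b(M,\chi')=1$, then the rank \eqref{eq:rank} equals $2m$.

(3) Let $P'\subset P$ be the subgroup generated by these characters. If $P'\ne P$, there is an embedded circle $Y\subset M$ on which all of $P'$ is trivial and some $\chi\in P$ is nontrivial. Then (2) gives an element of $P'$ which is nontrivial on $Y$, a contradiction.
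\end{proof}

\begin{example}
For $M=L(9,1)$, the only subgroup $P=P^\perp$ of $X_3(M)$ has order three. By the surgery formula of \cite{CG78}, its nontrivial elements have
\[
|\rho|=\Bigl|1-\frac{2\cdot 9\cdot 1\cdot 2}{3^2}\Bigr|=3,
\]
and they have $b=0$. So $L(9,1)$ bounds no topological rational homology ball.
\end{example}

\subsection{Relationship with previously known results}

The Euler characteristic count leading to \eqref{eq:bound} is that of Casson and Gordon \cite{CG86}. They used it for a lens space $M$ such that $\pi_1(M)\to\pi_1(W)$ is onto, as for the double branched cover of a ribbon disk. For a slice disk they avoided this assumption by passing to an infinite cyclic cover of the disk exterior, and Gilmer developed the resulting inequalities further \cite{Gil82}. A general rational homology ball has no infinite cyclic cover. For such a ball the earlier bounds contain a term depending on $W$, and they have been used to estimate the complexity of $W$ \cite{AGL18}. Theorem~\ref{thm:signature} removes this term for prime power characters.

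\section{Connected sums and the linking form}\label{sec:sums}

\subsection{Cancellation in pairs}

Let $M=M_1\#\cdots\#M_n$ be a sum of rational homology spheres. Write $X_i=X_p(M_i)$, so that $X_p(M)$ is the orthogonal sum of the~$X_i$. If $\chi=\sum\chi_i$ has exactly $w\ge1$ nontrivial components, the Mayer-Vietoris sequence gives
\begin{equation}\label{eq:sum}
b(M,\chi)=w-1+\sum_i b(M_i,\chi_i).
\end{equation}

\begin{theorem}\label{thm:pairing}
Suppose $W$ is a rational 1-solution for $M$, $X_1\ne0$, and $b(M_1,\chi)=0$ for all $\chi\in X_1$. Suppose also that one of the following holds:
\begin{enumerate}
\item[(a)] $X_1$ has order $p$;
\item[(b)] $|\rho(M_1,\chi)|>1$ for every nontrivial $\chi\in X_1$.
\end{enumerate}
Then there is an index $j\ne1$ with two properties. First, $X_1$ is isomorphic to a subquotient of~$X_j$. Second, for each nontrivial $\chi\in X_1$ there is a nontrivial $\nu\in X_j$ such that $\chi+\nu$ is null over~$W$. In particular $\rho(M_1,\chi)=-\rho(M_j,\nu)$.
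\end{theorem}

\begin{proof}
Let $P$ be as in Theorem~\ref{thm:signature}. We have $P\cap X_1=0$. In case (a) this holds because $X_1$ has no nonzero isotropic element, and in case (b) it follows from Theorem~\ref{thm:signature}(1). The annihilator in $X_1$ of the projection of $P$ is $P^\perp\cap X_1=0$. Hence $P$ projects onto~$X_1$.

Let $\chi\in X_1$ be nontrivial. Apply Theorem~\ref{thm:signature}(2), with $Y$ the punctured copy of $M_1$, to an element of $P$ projecting to $\chi$. We obtain $\chi'\in P$ with first component $\chi$ and $b(M,\chi')\le1$. By \eqref{eq:sum}, $\chi'$ has at most two nontrivial components. It has exactly two, since $P\cap X_1=0$. Thus $\chi'=\chi+\nu$, where $\nu\in X_{j(\chi)}$ is nontrivial and $j(\chi)\ne1$. Also $b(M,\chi')=1$, so $\chi'$ is null over~$W$.

It remains to show that $j(\chi)$ does not depend on~$\chi$. For $k\ne1$, let $U_k$ be the projection of $P\cap(X_1\oplus X_k)$ to~$X_1$. Since $P$ is isotropic, $U_k$ and $U_l$ are orthogonal for $k\ne l$. Fix a nontrivial $\chi_0\in X_1$ and put $j=j(\chi_0)$. Any $\chi$ which is not orthogonal to $\chi_0$ has $j(\chi)=j$, so it lies in~$U_j$. Such elements form the complement of a proper subgroup, so they generate~$X_1$. Hence $U_j=X_1$. By nonsingularity $U_k=0$ for $k\ne j$, so $j(\chi)=j$ for all nontrivial~$\chi$.

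Finally, $P\cap(X_1\oplus X_j)$ surjects onto $X_1$ and injects into~$X_j$.
\end{proof}

\begin{corollary}\label{cor:prime}
Suppose $M$ bounds a rational 1-solution and each $X_i$ has order $1$ or~$p$. Then the indices with $X_i\ne0$ can be grouped into pairs $\{i,j\}$, each admitting an isomorphism $X_i\to X_j$ which changes the sign of both the linking form and~$\rho$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:cyclic}, Theorem~\ref{thm:pairing} applies to every summand with $X_i\ne0$. So there is $j\ne i$ with $P\cap(X_i\oplus X_j)\ne0$. Since $P$ meets $X_i$ and $X_j$ trivially, this intersection is the graph of an isomorphism. The isomorphism changes the sign of the linking form because $P$ is isotropic, and it changes the sign of $\rho$ by Theorem~\ref{thm:pairing}.

Nonzero elements of $P\cap(X_i\oplus X_j)$ and $P\cap(X_i\oplus X_k)$ with $j\ne k$ would not be orthogonal. So $j$ is determined by $i$, and the indices are paired.
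\end{proof}

For example, let $p\equiv3\pmod4$, and suppose the $p$-primary part of $H_1(N)$ is $\Z/p$. Then $N$ has infinite order in $\Theta$, since $-1$ is not a square modulo~$p$. The analogous statement for knots is a theorem of Livingston and Naik \cite{LN99}.

\begin{theorem}\label{thm:lens}
A connected sum of lens spaces of prime orders bounds a topological rational homology ball if and only if its summands can be grouped into pairs $\{L,-L\}$.
\end{theorem}

\begin{proof}
The manifold $L\#-L$ bounds the product of a punctured $L$ with an interval. Conversely, apply Corollary~\ref{cor:prime} for each prime. For $p=2$ the only lens space is $\RP^3\cong-\RP^3$. For odd $p$, use the theorem of Atiyah and Bott \cite[Section~7]{AB68} (see also \cite{APS75}): two lens spaces are orientation-preservingly diffeomorphic if an isomorphism of their fundamental groups matches all their $\rho$-invariants.
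\end{proof}

\subsection{Satellite construction and torsion}

Let $c$ be a framed knot in $M$ and let $J\subset S^3$ be a knot with exterior~$E_J$. Form $M(c,J)$ by replacing a neighborhood of $c$ with $E_J$. The meridian of $J$ is glued to the framing curve of $c$, and the longitude of $J$ to the meridian of~$c$. There is a degree one map $M(c,J)\to M$ which identifies first homology groups, characters and linking forms.

Let $\chi$ be a $p$-character, put $\omega=\chi(c)$, and let $R\subset\C$ be a subring containing the values of~$\chi$. Let $V$ be a Seifert matrix of $J$, and recall that $\Delta_J(\omega)\ne0$. With the appropriate sign convention for the Levine-Tristram signature $\sigma_J$, we have the standard formulas
\begin{align}
\rho(M(c,J),\chi)&=\rho(M,\chi)+\sigma_J(\omega),\label{eq:satrho}\\
H_1(M(c,J);R)&\cong H_1(M;R)\oplus\Coker(V-\omega V^T).\label{eq:sathom}
\end{align}
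Compare \cite{Lit84}. For \eqref{eq:satrho}, glue the products of $M$ and of the zero surgery on $J$ with an interval along a solid torus. The second homology of this cobordism, twisted or not, comes from its boundary. For \eqref{eq:sathom}, the degree one map is split surjective on twisted homology. By excision its kernel is that of $E_J\to S^1\times D^2$. Taking $R=\C$, we see that $b(M,\chi)$ is unchanged by the construction.

\begin{theorem}\label{thm:kernel}
The kernel of $\Theta\to W(\Q/\Z)$ contains $\Z^\infty\oplus(\Z/2)^\infty$.
\end{theorem}

\begin{proof}
For an odd prime $p$, the lens space $L(p,1)$ has no orientation-reversing diffeomorphism. By Theorem~\ref{thm:lens} the manifolds $\#^4L(p,1)$ are linearly independent. They lie in the kernel since $W(\Q/\Z)$ has exponent four.

For the torsion, let $J_k$ be the connected sum of $k\ge0$ copies of the torus knot $T_{2,5}$, with exterior $E_k$, meridian $\mu$ and longitude~$\lambda$. Define a linear map $\phi$ of $\partial E_k$ by
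\[
\phi(\mu)=2\mu+\lambda,\qquad \phi(\lambda)=-5\mu-2\lambda.
\]
It has determinant one and $\phi^2=-1$. Put $N_k=E_k\cup_\phi-E_k$. Then $H_1(N_k)=\Z/5$, and the meridians of the two pieces satisfy $\mu_1=2\mu_2$.

Since $J_k$ is invertible, $E_k$ has an orientation-preserving homeomorphism $\iota$ which restricts to $-1$ on the boundary. Map the first piece to the second by the identity, and the second to the first by~$\iota$. These maps agree on the torus because $\phi\iota\phi=1$. They define an orientation-reversing homeomorphism of $N_k$, so $2[N_k]=0$ in~$\Theta$.

The manifold $N_k$ is obtained from the lens space $N_0$ by satellite constructions along its two cores. So it has the linking form of $N_0$, and $N_k\#N_0$ lies in the kernel. For a primitive fifth root of unity $\omega$, the signatures of $T_{2,5}$ at $\omega$ and $\omega^2$ differ by~$2$. Hence \eqref{eq:satrho} gives
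\[
\rho(N_k,\chi)=\rho(N_0,\chi)\pm2k \qquad\text{for nontrivial }\chi.
\]
Choose $0=k_0<k_1<k_2<\cdots$ so that $\max_\chi|\rho(N_{k_i},\chi)|$ is strictly increasing. In a nonempty sum of distinct classes $[N_{k_i}\#N_0]$ with $i\ge1$, the summand of largest index has no partner in the sense of Corollary~\ref{cor:prime}. So these classes generate $(\Z/2)^\infty$.
\end{proof}

\section{Generators of the rational homology cobordism group}\label{sec:generators}

In this section $p=5$, and we prove the following.

\begin{theorem}\label{thm:generators}
For $r\ge1$, let $\cP_r\subset\Theta$ be the subgroup generated by the plumbed rational homology spheres together with all rational homology spheres $N$ such that $\dim H_1(N;\Z/5)<r$. There are infinitely many 3-manifolds with first homology $(\Z/5)^r$ which are linearly independent in $\Theta/\cP_r$. The same holds for smooth rational homology cobordism.
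\end{theorem}

Theorem~\ref{thm:pairing} will force a suitable manifold to cancel against a single other summand, whose homology is at least as large. To rule out plumbed summands we need one more invariant.

\subsection{A parity invariant}

Let $\zeta$ be a primitive root of unity of order $5^a$, with $a\ge1$. We have $19\equiv-1\pmod5$ and $19^2\not\equiv1\pmod{25}$. So $19$ generates the subgroup of index two in $(\Z/5^a)^\times$, and this subgroup contains~$-1$. It follows that $\Z[\zeta]$ has exactly two primes over $19$, each unramified and invariant under complex conjugation. Let $R_1$ and $R_2$ be the localizations at these primes.

For a $5$-character $\chi$ of a rational homology sphere $M$, take $a$ large enough and define
\[
\epsilon(M,\chi)=\operatorname{length}TH_1(M;R_1)+\operatorname{length}TH_1(M;R_2)\in\Z/2,
\]
with coefficients twisted by~$\chi$. Increasing $a$ gives unramified extensions of the $R_i$, so it does not change the lengths.

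\begin{lemma}\label{lem:parity}
The invariant $\epsilon$ is additive under connected sum. It vanishes for the trivial character, and for any character which is null over a rational 1-solution.
\end{lemma}

\begin{proof}
The twisted first homology of a connected sum is the direct sum of those of the summands and a free module. For the trivial character, both lengths equal the exponent of $19$ in $|H_1(M)|$. For a null character, both lengths are even by Lemma~\ref{lem:metabolizer}.
\end{proof}

\begin{lemma}\label{lem:plumbed}
If $N$ is a plumbed rational homology sphere, then $\epsilon(N,\nu)=0$ for every $5$-character~$\nu$.
\end{lemma}

\begin{proof}
Let $R$ be $R_1$ or $R_2$. If $\omega\ne1$ is a root of unity of $5$-power order, then $\omega-1$ is a unit in~$R$. So a circle bundle is $R$-acyclic whenever the character is nontrivial on its fiber.

Write $N=\partial V$, where $V$ is the plumbing, with spheres $S_v$ and fiber circles~$m_v$. Let $\cD$ be the set of vertices with $\nu(m_v)\ne1$. Let $V_1$ be a thin regular neighborhood of $\bigcup_{v\in\cD}S_v$, and let $V_0$ be the closure of $V-V_1$. The group $\pi_1(V_0)$ is the quotient of $\pi_1(N)$ by the $m_v$ with $v\notin\cD$, so $\nu$ extends over~$V_0$.

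The manifold $\partial V_1$ is a union of circle bundles with fibers $m_v$, $v\in\cD$, glued along tori which contain these fibers. Hence it is $R$-acyclic, and $H_*(\partial V_0;R)=H_*(N;R)$. The manifold $V_0$ deformation retracts to $\partial V_1\cup Z$, where
\[
Z=\bigcup_{v\notin\cD}(S_v\cap V_0).
\]
The intersection $Z\cap\partial V_1$ consists of fibers $m_w$ with $w\in\cD$, so it is also $R$-acyclic. Thus $H_*(V_0;R)=H_*(Z;R)$.

The space $Z$ consists of spheres and punctured spheres meeting at points. Up to homotopy it is a graph with 2-spheres attached at points, one for each $S_v$ which is disjoint from~$V_1$. Therefore $H_1(V_0;R)$ is free, and $H_2(V_0;R)$ is free on these spheres. Each component of their union is simply connected, so we can trivialize the coefficients over it. The intersection form on $H_2(V_0;R)$ is then given by a principal submatrix $Q_0$ of the integral plumbing matrix. This submatrix depends only on~$\cD$.

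By duality and the freeness of $H_1(V_0;R)$, the module $H_2(V_0,\partial V_0;R)$ is the dual of $H_2(V_0;R)$. The exact sequence of $(V_0,\partial V_0)$ now shows that $H_1(N;R)$ is an extension of a free module by $\Coker(Q_0)\otimes R$. So $TH_1(N;R)\cong T\Coker(Q_0)\otimes R$, and its length is the same for $R_1$ and~$R_2$.
\end{proof}

\subsection{Construction of examples}

\begin{lemma}\label{lem:seed}
There is a closed 3-manifold $M_0$ with $H_1(M_0)\cong(\Z/5)^r$ such that $b(M_0,\chi)=0$ for every character $\chi$, and $\epsilon(M_0,\chi_0)=1$ for some nontrivial character~$\chi_0$.
\end{lemma}

\begin{proof}
Start with $M=\#^rL(5,1)$, and suppose $b(M,\chi)>0$ for some~$\chi$. Since $H_1(H_1(M);\chi)=0$, the space $H_1(M;\chi)$ is spanned by classes of null-homologous loops. Choose a null-homologous knot which is nonzero in $H_1(M;\chi)$. Let $E$ be its exterior, with meridian $\mu$ and Seifert longitude~$\lambda$. Let $M_{(n)}$ be the Dehn filling of $E$ along $\mu+n\lambda$. Then $M_{(0)}=M$, and all the $M_{(n)}$ have the same first homology and the same characters.

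Every such character $\chi'$ is trivial on $\partial E$. By duality, the image of $H_1(\partial E;\C)$ in $H_1(E;\chi')$ is one-dimensional. Also $H_1(M_{(n)};\chi')$ is the quotient of $H_1(E;\chi')$ by the class of $\mu+n\lambda$. So
\[
b(M_{(n)},\chi')\ge\dim H_1(E;\chi')-1,
\]
with equality for all but at most one~$n$. For $\chi'=\chi$, the class $\lambda$ is nonzero modulo~$\mu$. Hence $\mu=0$ in $H_1(E;\chi)$, and the exceptional value is $n=0$. For large $n$, therefore, replacing $M$ by $M_{(n)}$ decreases $\sum_{\chi'}b(M,\chi')$. After finitely many steps all these Betti numbers vanish.

Now fix a nontrivial character~$\chi_0$. If $\epsilon(M,\chi_0)=1$, take $M_0=M$. Otherwise choose a framed knot $c$ with $\omega=\chi_0(c)\ne1$, and a knot $J$ with
\[
\Delta_J(t)=1+10(2-t-t^{-1}).
\]
The number $2-\omega-\bar\omega\in\Q(\sqrt5)$ has trace $5$ and norm~$5$. So $\Delta_J(\omega)$ has norm $1+50+500=19\cdot29$ from $\Q(\sqrt5)$ to~$\Q$. Its valuations in $R_1$ and $R_2$ therefore add up to one. By \eqref{eq:sathom}, $M_0=M(c,J)$ has the required properties.
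\end{proof}

Choose disjoint framed knots $c_1,\dots,c_r$ representing a basis of $H_1(M_0)$. Let $J$ be the trefoil with $\sigma_J(\omega)=2$ at all primitive fifth roots of unity. Let $M(k)$ be obtained from $M_0$ by the satellite construction along every $c_i$, using the connected sum of $k$ copies of~$J$.

The Alexander polynomial of the trefoil is a unit at fifth roots of unity. So by \eqref{eq:sathom}, $M(k)$ still has the properties in Lemma~\ref{lem:seed}. By \eqref{eq:satrho}, every nontrivial $\chi$ satisfies
\[
2k\le\rho(M(k),\chi)-\rho(M_0,\chi)\le 2kr.
\]
We can therefore choose $M_i=M(k_i)$, for $i\ge1$, such that the sets
\[
S_i=\{\rho(M_i,\chi)\mid\chi\text{ nontrivial}\}
\]
are pairwise disjoint and consist of numbers greater than~$1$.

\subsection{Proof of linear independence}

\begin{proof}[Proof of Theorem~\ref{thm:generators}]
Suppose $\sum a_i[M_i]\in\cP_r$ with some $a_s\ne0$. Reversing orientations, we may assume $a_s>0$. The generators of $\cP_r$ are closed under orientation reversal. So a connected sum
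\[
\bigl(\#_i\,a_iM_i\bigr)\#N_1\#\cdots\#N_l
\]
bounds a rational homology ball $W$, where each $N_j$ is plumbed or has $\dim H_1(N_j;\Z/5)<r$.

Apply Theorem~\ref{thm:pairing}(b) to one copy of~$M_s$. We obtain another summand $N$ such that $(\Z/5)^r$ is a subquotient of $X_5(N)$. We also obtain a nontrivial $\nu\in X_5(N)$ such that $\chi_0+\nu$ is null over~$W$.

Since $\rho(N,\nu)\in-S_s$, the summand $N$ is not a copy of any $M_i$, nor of $-M_i$ with $i\ne s$. No copy of $-M_s$ occurs in the sum. So $N$ is one of the~$N_j$. It has $\dim H_1(N;\Z/5)\ge r$, and hence it is plumbed. Lemmas \ref{lem:parity} and~\ref{lem:plumbed} now give
\[
1=\epsilon(M_s,\chi_0)=\epsilon(N,\nu)=0,
\]
a contradiction. A smooth relation is in particular a topological one, so the smooth statement follows.
\end{proof}

\section{Whitney tower cobordism}\label{sec:whitney}

We return to integral cobordisms. Let $W$ be a cobordism from $M$ to $M'$, and put $\pi=\pi_1(W)$ and $2m=\rank H_2(W,M)$. If $W$ is \emph{2-solvable} in the sense of \cite[Definition~2.8]{Cha14}, then both inclusions are isomorphisms on $H_1$, and there are classes $\ell_i,d_j\in H_2(W;\Z[\pi/\pi^{(2)}])$, for $1\le i,j\le m$, with
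\[
\lambda(\ell_i,\ell_j)=0,\qquad \lambda(\ell_i,d_j)=\delta_{ij}.
\]
Manifolds which are height two Whitney tower cobordant are 2-solvably cobordant \cite[Remark~2.11]{Cha14}.

\begin{theorem}\label{thm:whitney}
Suppose $M$ and $M'$ are closed 3-manifolds with first homology $\Z/q$, where $q$ is prime. Let $\widetilde M$ and $\widetilde M'$ be their $q$-fold cyclic covers. If $M$ and $M'$ are 2-solvably cobordant, then $\widetilde M\#-\widetilde M'$ is a rational homology sphere which bounds a rational 1-solution. Consequently it satisfies the conclusions of Theorem~\ref{thm:signature} for every prime~$p$.
\end{theorem}

\begin{proof}
Let $W$ be a 2-solvable cobordism, and let $\widetilde W$ be its $q$-fold cyclic cover. By Corollary~\ref{cor:cyclic}, the covers $\widetilde M$, $\widetilde M'$ and $\widetilde W$ have $b_1=0$. Remove from $\widetilde W$ a neighborhood of an arc joining its two boundary components, and call the result~$V$. Then $\partial V=\widetilde M\#-\widetilde M'$ and $\pi_1(V)=\pi^{(1)}$.

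The Euler characteristic of $W$ is $2m$, so that of $V$ is $2mq+1$. Hence $b_2(V)=2mq$. Let $t\in\pi$ generate $H_1(W)$. The classes $t^k\ell_i$ and $t^kd_j$, for $0\le k<q$, can be moved off the arc. They give classes in $H_2(V;\Z[\pi^{(1)}/\pi^{(2)}])$ with the intersections required of a rational 1-solution.
\end{proof}

\begin{example}
Let $J$ be the algebraically slice twist knot whose double branched cover is $L(25,2)$, and let $M'$ be the result of $2$-surgery on~$J$. We compare $M'$ with $M=\RP^3$.

A nontrivial finitely generated subgroup of a group in $D(R)$ has nonzero first homology with coefficients in $R$ \cite{Str74,HS83}. It follows that a finitely generated group with abelianization $\Z/2$ has image of order at most two in any such group. For the character of order two, $M$ and $M'$ have the same $\rho$-invariant, since $\sigma_J(-1)=0$. So the amenable signature theorem of \cite{Cha14} gives no obstruction at any height.

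On the other hand, $L(25,2)$ has a character of order five with $|\rho|=5$ \cite{CG86}. The double cover $\widetilde M'$ is obtained from $L(25,2)$ by $\pm1$-surgery on a null-homologous knot. The trace of this surgery has one 2-handle, so the corresponding character of $\widetilde M'$ has $|\rho|\ge3$. It has $b=0$ by Corollary~\ref{cor:cyclic}, and it lies in the unique metabolizer of $X_5(\widetilde M')\cong\Z/25$. By Theorems \ref{thm:whitney} and~\ref{thm:signature}(1), $M'$ is not height two Whitney tower cobordant to $\RP^3$.
\end{example}

\end{document}
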